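\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{example}{Example}
\newtheorem*{hypothesis*}{Hypothesis}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\OO{\mathcal O}\def\G{\mathcal G}\def\D{\mathcal D}\def\M{\mathcal M}
\def\GL{{\rm GL}}\def\Sel{{\rm Sel}}\def\Sym{{\rm Sym}}\def\Fr{{\rm Fr}}\def\End{{\rm End}}
\def\bc{\boldsymbol\chi}\def\bt{\boldsymbol\theta}\def\W{\mathbf W}\def\V{\mathbf V}\def\E{\mathbf E}

\title{Pullbacks of Eisenstein series and a Selmer rank formula for $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11F33, 11G40, 11R23}

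\begin{document}
\begin{abstract}
Let $\Pi$ be a regular algebraic self-dual cuspidal representation of $\GL_{2n}$ over $\Q$, ordinary at an odd prime $p$, whose $p$-adic Galois representation is strongly irreducible. We prove that the rank of its Bloch-Kato Selmer group is the least order of vanishing, in the $p$-adic limit, of the Mazur-Tate elements formed from its twisted central values. There is no restriction on $n$, on the weight, or on the rank. The theorem applies to $\Sym^2(g)\otimes f$ and to all odd symmetric powers of non-CM elliptic curves. It implies both directions of the Bloch-Kato conjecture in rank zero, the parity conjecture, and the existence of non-vanishing Dirichlet twists.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The pullback formula of Ichino \cite{Ich} and its nearly holomorphic extension by Chen \cite{Chen} show that the central value of $\Sym^2(g)\otimes f$ is an algebraic multiple of a period. Such algebraic numbers, and the congruences among them, are expected to govern Selmer groups. For an elliptic curve, Mazur and Tate \cite{MT} predicted that the rank is visible in the congruences among the central values of its Dirichlet twists. In this article we use pullbacks of Eisenstein series to prove a rank formula of this kind in every even degree.

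Let $\Pi$ be a cuspidal automorphic representation of $\GL_{2n}(\A)$ of conductor $N_\Pi$, and let $p$ be an odd prime.
\begin{hypothesis*}[H]\noindent
\begin{itemize}
\item $\Pi$ is self-dual, and $\Pi_\infty$ has parameter $\bigoplus_{i=1}^n{\rm Ind}(z/\bar z)^{a_i}$ with $a_1>\dots>a_n>0$ in $\frac12+\Z$.
\item The $p$-adic representation $V$ of $G_\Q$ with $L(s,V)=L(s+\frac12,\Pi)$ is absolutely irreducible on every open subgroup.
\item $p\nmid N_\Pi$, and $V|_{G_{\Q_p}}$ has an $n$-dimensional subrepresentation $V^+$ with positive Hodge-Tate weights.
\end{itemize}
\end{hypothesis*}
For square-free $m$ prime to $pN_\Pi$, let $\Gamma_m$ be the maximal $p$-quotient of $(\Z/m)^\times$. By Proposition \ref{P:MT} there are a period $\Omega$, a finite extension $\OO$ of $\Z_p$, and elements $\theta_m\in\OO[\Gamma_m]$ with
\begin{equation}\label{E:theta}
\chi(\theta_m)=\frac{L^{(m)}(\frac12,\Pi\otimes\chi)}{\mathfrak g_m(\chi)^n\,\Omega}
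\end{equation}
for all characters $\chi$ of $\Gamma_m$. Here $\mathfrak g_m$ is the Gauss sum modulo $m$, and the Euler factors at $m\infty$ are omitted. For a prime $\ell$ and a generator $\gamma$ of $\Gamma_\ell$, write
$$\theta_\ell=\sum_{0\le k<|\Gamma_\ell|}\delta_k(\ell)(\gamma-1)^k.$$
Call a sequence of primes $(\ell_M)$ \emph{admissible} if $\ell_M\to1$ in $\Z_p$ and $\det(1-{\rm Frob}_{\ell_M}^2\,|\,V)$ has bounded $p$-adic valuation.

\begin{thm}[see Theorem \ref{T:MC}]\label{T:1}
Assume Hypothesis (H), and put $h=\dim H^1_f(\Q,V)$.
\begin{enumerate}
\item If $k<h$, then $\delta_k(\ell_M)\to0$ along every admissible sequence.
\item There is an admissible sequence along which $\delta_h(\ell_M)$ has bounded valuation.
\end{enumerate}
\end{thm}

For $n=1$, Selmer ranks have been computed from modular symbols by Kurihara \cite{Kur}, Kim \cite{Kim}, Burungale-Castella-Grossi-Skinner \cite{BCGS} and Kim-Pollack \cite{KP}; see \cite{BH} for the Mazur-Tate conjectures. These works rest on Kato's Euler system. Kurihara and Sakamoto \cite{KS} develop the algebraic theory for self-dual representations of any dimension, and connect it with $L$-values for elliptic curves. We know of no earlier formula in arbitrary rank for $n>1$.

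\begin{example}
Let $A/\Q$ be an elliptic curve without complex multiplication, and $p$ an odd prime of good ordinary reduction. By \cite{NT}, Hypothesis (H) holds for $\Sym^{2n-1}A$ for every $n$.
\end{example}

\begin{example}
Let $f\in S_{2\kappa'}(\Gamma_0(N))$ and $g\in S_{\kappa+1}(\Gamma_0(N))$ be non-CM newforms of different weights, both ordinary at $p\nmid2N$. Then $\Sym^2(g)\otimes f$ is automorphic \cite{KSh} and satisfies (H), with $\{a_i\}=\{\kappa+\kappa'-\frac12,\ \kappa'-\frac12,\ |\kappa-\kappa'+\frac12|\}$. One may take $g=\Delta$, $f=\Delta E_{10}$ and $p=11$. This is a case of Ichino's formula, and the centre is the only critical point.
\end{example}

\begin{corollary}\label{C:1}
Assume Hypothesis (H).
\begin{enumerate}
\item $L(\frac12,\Pi)\ne0$ if and only if $H^1_f(\Q,V)=0$.
\item $\varepsilon(\frac12,\Pi)=(-1)^h$.
\item $L(\frac12,\Pi\otimes\chi)\ne0$ for infinitely many Dirichlet characters $\chi$ of prime conductor.
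\end{enumerate}
\end{corollary}

\begin{rmk}\noindent
\begin{itemize}
\item[(1)] The implication $L(\frac12,\Pi)\ne0\Rightarrow H^1_f=0$ is known under various hypotheses for $n=2$ \cite{LZ,Swe2}. Peng \cite{Peng} proves an analogue over CM fields, and states the case of $\Sym^{2n-1}A$ over $\Q$ as a conjecture. The converse is proved in \cite{SU1,Wan} when $0$ and $1$ are not Hodge-Tate weights, a condition that fails in Example 1 and in Ichino's case. Non-vanishing twists were known in degree at most four \cite{RY}, and for ordinary $\Pi$ with a non-central critical point \cite{DJR}.
\item[(2)] When $h>0$ we do not determine ${\rm ord}_{s=1/2}L(s,\Pi)$.
\item[(3)] We use the endoscopic classification for quasi-split unitary groups \cite{Mok}, and hence the stabilization of the twisted trace formula on which it rests.
\end{itemize}
\end{rmk}

The elements $\theta_m$ converge to a power series $\bt$, which we identify near the trivial character with the determinant of a Selmer complex. We follow the method of Eisenstein congruences of Ribet \cite{Rib} and Skinner-Urban \cite{SU2}. Its usual obstacle in higher rank is to show that the Klingen Eisenstein series survives at a zero of $\bt$. There are two new ingredients. First, we use pullbacks to all the groups ${\rm U}(n+r,n+r)$, in analogy with the tower of Rallis \cite{Ral}. They are non-zero for large $r$, and the first non-zero one is cuspidal. Second, we deduce only that zeros of $\bt$ carry Selmer classes, and we recover multiplicities from the norm relation: at a suitable auxiliary prime, the zero of the Euler factor and the Selmer divisor merge into one smooth hypersurface. This replaces an Euler system.

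Ultrafilter limits of Selmer groups are due to Sweeting \cite{Swe1}, and Kriz and Nordentoft \cite{KN} interpolate $L$-values in the tame direction. Controlling Selmer groups by twisting goes back to Mazur and Rubin \cite{MR}. The closest work in method is \cite{OAI}, on elliptic curves of rank at most one. It already contains tame limits of congruences on unitary groups, the commutator device of \S\,\ref{SS:primes}, and limiting matrix algebras like those of \S\,\ref{S:Ribet}.

After fixing notation in \S\,\ref{S:not}, we construct $\bt$ in \S\,\ref{S:MT} and study the Selmer complexes in \S\,\ref{S:Sel}. In \S\,\ref{S:padic} we collect facts on $p$-adic automorphic forms. The tower of pullbacks is built in \S\,\ref{S:tower} and yields Selmer classes in \S\,\ref{S:Ribet}. The main results are proved in \S\,\ref{S:main}. The non-vanishing of the tower is postponed to \S\,\ref{S:top}.

\section{Notation and conventions}\label{S:not}
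\subsection{Notation}
Fix $\C\simeq\C_p$. Let $E/\Q_p$ be a finite extension, enlarged when necessary, with integers $\OO$ and uniformizer $\varpi$. Let $\breve\OO$ be the completed maximal unramified extension of $\OO$. Frobenius elements are geometric and correspond to uniformizers. The cyclotomic character $\epsilon$ has Hodge-Tate weight $1$. We assume (H) throughout. Then every $\Pi_v$ is tempered and corresponds to $V|_{G_{\Q_v}}$ \cite{Car}, and $V$ has an alternating pairing into $E(1)$ \cite{BC}. We say that integers converge \emph{as weights} if they converge in $\Z/(p-1)\times\Z_p$.

\subsection{Systems of primes}\label{SS:sys}
Fix a non-principal ultrafilter on the indices $M\in\mathbb N$. Limits in $M$ and the words ``almost all $M$'' refer to it. A \emph{system} consists of $s\geq 0$ sequences of primes $\ell_{i,M}\to1$ in $\Z_p$, distinct for each $M$, with generators of the groups $\Gamma_{\ell_{i,M}}$. We call each sequence a prime of the system, and call the system admissible if all its primes are. Put
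$$m_M=\prod_i\ell_{i,M},\qquad\Lambda_M=\OO[\Gamma_{m_M}],\qquad\Lambda=\OO[[T_1,\dots,T_s]].$$
Sending $1+T_i$ to the $i$-th generator presents $\Lambda_M$ as a quotient of $\Lambda$ by an ideal tending to $0$. So every sequence in $\prod_M\Lambda_M$ has a limit in $\Lambda$. The group $\G=G_\Q^{\mathbb N}$ acts on any fixed Galois representation through the limit map $\G\to G_\Q$. The characters ${\rm Frob}_v\mapsto[v]\in\Lambda_M$ have a limit $\bc:\G\to\Lambda^\times$, and we also write $\bc$ for each of them.

Let $g=(g_M)\in\G$ with $\epsilon(g)=1$. To \emph{adjoin a prime with Frobenius $g$} is to add a sequence $(\ell_M)$ such that ${\rm Frob}_{\ell_M}=g_M$ on a finite Galois extension $F_M$ of $\Q$. The $F_M$ exhaust $\overline\Q$, and $F_M$ contains the fields cut out by all finite data of index $M$ in use. Chebotarev's theorem provides such sequences.

A \emph{point} is an element $y\in(\varpi\OO)^s$. It gives a character $\chi_y$, and maps $\Lambda_M\to\OO/\varpi^{a(M)}$ with $a(M)\to\infty$. The point with character $\chi_y^{-1}$ is written $y^{-1}$. If $x_M$ is a bounded sequence of vectors of Banach spaces with coefficients in $\Lambda_M$, put $\|x(y)\|=\lim\|x_M(y)\|$. This function of $y$ is locally constant where it is non-zero.

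We call $y$ \emph{good} if $\chi_y(v)$ is transcendental over $\Q$ for all rational primes $v$ outside a finite set, and equals $1$ on that set. The primes of that set are \emph{exceptional}.

Given an irreducible hypersurface germ and countably many analytic functions not vanishing identically on it, there is a curve germ in it on which none of them vanishes identically. Indeed, project finitely to an affine space, take norms, and choose a line, using that $E$ is uncountable. We call such a curve \emph{generic}. Suppose that each $\bc(v)$ is $1$ or transcendental at the centre, and that only finitely many are identically $1$ on the hypersurface. Then all but countably many points of a generic curve are good.

\section{Mazur-Tate elements}\label{S:MT}
\begin{prop}\label{P:MT}
There are $\Omega\in\C^\times$ and $\theta_m\in\OO[\Gamma_m]$ satisfying \eqref{E:theta}.
\end{prop}
\begin{proof}
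The representation $\Pi$ has a Shalika model $\varphi\mapsto S_\varphi$. By \cite{FJ}, the period of $\varphi$ over $H=\GL_n\times\GL_n$ against $\chi(\det x_1/\det x_2)$ is the product of the local integrals $\int S_{\varphi_v}({\rm diag}(x,1))\chi_v(\det x)\,dx$. Fix a cohomological vector $\varphi$, spherical outside $N_\Pi$, whose finite local integrals are $L(\frac12,\Pi_v\otimes\chi_v)$ for unramified $\chi_v$. The archimedean factor is non-zero \cite{Sun}.

Consider a translate of $\varphi$ by an element prime to $p$, and a level subgroup of $H$ fixing it. Its integral over a connected component of the locally symmetric space of $H$ is the value of a compactly supported class on a cycle \cite{GR,DJR}. All these values are therefore $p$-integral after division by one period $\Omega$.

For $\ell\mid m$, replace $\varphi_\ell$ by
$$\ell^{-n^2}\sum_{x\in\ell^{-1}{\rm M}_n(\Z_\ell)/{\rm M}_n(\Z_\ell)}\psi_\ell(-{\rm tr}\,x)\begin{pmatrix}1&x\\0&1\end{pmatrix}\varphi_\ell,$$
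where $\psi_\ell$ is the standard additive character. The Shalika function of this vector is the characteristic function of $1+\ell{\rm M}_n(\Z_\ell)$. Hence its local integral is $[H(\Z_\ell):H_\ell]^{-1}$, where $H_\ell=\{x_1\equiv x_2\bmod\ell\}$. Grouping the $x$ into $H_\ell$-orbits writes the vector as an integral combination of traces, down to level $H_\ell$, of translates of $\varphi_\ell$. Our character is trivial on $H_\ell$, and summing over the components of level $H_\ell$ cancels the index. So the numbers $L^{(m)}(\frac12,\Pi\otimes\chi)/\Omega$ are the values of an element of $\breve\OO[\Gamma_m]$.

The Gauss sums are the values of an element of the same ring with augmentation $\pm1$, which is a unit. The quotient \eqref{E:theta} has coefficients in $\OO$ by the Galois equivariance proved in \cite{GR}.
\end{proof}

For a system, put $\bt=\lim\theta_{m_M}\in\Lambda$ and $\V=V\otimes\bc^{-1}$. Adjoin a prime with Frobenius $g$ and variable $T$. The eigenvalues of $g$ on $V$ are stable under inversion, so \eqref{E:theta} shows that the new series $\bt'$ satisfies
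\begin{equation}\label{E:norm}
\bt'|_{T=0}=\text{unit}\cdot\det(1-g\,|\,\V)\cdot\bt.
\end{equation}
For primitive $\chi$, the functional equation reads $\chi(\theta_m)=\varepsilon(\frac12,\Pi)\chi(N_\Pi)\chi^{-1}(\theta_m)$. This becomes an identity in $\Lambda_M$ after multiplication by $\prod T_i$. Since $\Lambda$ is a domain,
\begin{equation}\label{E:FE}
\bt(y)=\varepsilon(\tfrac12,\Pi)\,\chi_y(N_\Pi)\,\bt(y^{-1}).
\end{equation}

\section{Selmer complexes}\label{S:Sel}
\subsection{Setting}
A \emph{family} $\W$ is one of
$$V(j)\otimes\eta\bc^{\pm1}\quad(j\ge0),\qquad E(j)\otimes\eta\bc^{\pm2}\quad(j\ge1),$$
where $\eta^2=1$ and $\eta$ is trivial on $G_{\Q_p}$. Let $\W^+$ be the corresponding twist of $V^+$ in the first case, and $0$ in the second. Fix a finite set $\Sigma$ containing the primes dividing $pN_\Pi$ and those ramified in $\eta$.

Choose a lattice and form the Selmer complex $C_M$ of $G_{\Q,\Sigma m_M}$ over $\Lambda_M$ \cite{Nek}. The local condition is $\W^+$ at $p$, zero at the other primes of $\Sigma$, and unrestricted at $m_M$. These complexes are perfect and compatible with base change, and their minimal models have bounded ranks. The limit of the minimal models is a finite free complex $C$ over $\Lambda$. Its cohomology modulo an open ideal is the limit of that of the $C_M$; compare \cite{Swe1}.

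A \emph{limit cochain} is a sequence of continuous cochains with values in the lattice modulo $\varpi^{a(M)}$, where $a(M)\to\infty$. We view it as a cochain of $\G$ and invert $p$. Let $y$ be good or $0$. Purity or transcendence gives $H^0(\Q_v,\W_y)=0$ for $v\ne p$, and $H^0=H^2=0$ at $p$ for $\W_y^+$, and $H^0(\Q_p,\W_y/\W_y^+)=0$. Hence
$$\Sel(\W,y)=H^1(C\otimes_yE)$$
is the space of classes of limit cocycles satisfying the local conditions. It does not depend on $\Sigma$.

Suppose $y\ne0$ or $\W=\V$. Then $H^0=H^3=0$, so near $y$ the complex is given by a single matrix $\mathsf A$ with $\mathsf A(y)=0$, whose source at $y$ is $\Sel(\W,y)$. The Euler characteristic formula gives $\dim H^2\ge\dim H^1$, with equality for twists of $V$. If no coordinate of $y$ is zero, the local cohomology at the primes of the system vanishes. In that case $H^2$ is dual to the Selmer group $\Sel^*(\W,y)$ of $\W_y^\vee(1)$ with the orthogonal conditions. In particular $\dim\Sel(\V,y)=\dim\Sel(\V,y^{-1})$.

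For $\W=\V$ put $\D=\det\mathsf A$, which is locally defined up to a unit. Adjoining a prime changes the complex at $T=0$ by the cone of $g-1$. Hence
\begin{equation}\label{E:normalg}
\D'|_{T=0}=\text{unit}\cdot\det(1-g\,|\,\V)\cdot\D.
\end{equation}
For an admissible system $\Sel(\V,0)=H^1_f(\Q,V)$, so $\D$ vanishes at $0$ to order at least $h$.

\subsection{Heights}
In this subsection, either the system is empty, or $y$ is good with no zero coordinate. Let $\G_0\subset\G$ consist of the sequences fixing all $p$-power roots of all rational numbers.

Let $c\in\Sel(\W,y)$ and $c'\in\Sel^*(\W,y)$. The cocycle $c\cup c'$ is locally trivial everywhere, so it is the coboundary $\partial b$ of a limit cochain. For $g\in\G_0$ with $g-1$ invertible on $\W_y$, put
$$[c,c']_g=b(g)-\langle(g-1)^{-1}c(g),c'(g)\rangle.$$
By Kummer theory this is independent of $b$.

\begin{lemma}\label{L:height}
Adjoin primes with such Frobenius elements $g_1,\dots,g_k$. The Selmer group at $(y,0)$ is $\Sel(\W,y)$. Let $u$ be a direction in the new variables. For a suitable choice of generators, $d\mathsf A(u)c=0$ implies $\sum_iu_i[c,c']_{g_i}=0$ for all $c'$.
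\end{lemma}
\begin{proof}
The local cohomology at the new primes vanishes, which gives the first claim. Let $\lambda$ be the logarithmic derivative of the twisting character in the direction $u$. The hypothesis says that $c$ lifts to a Selmer cocycle $c+tc_1$ modulo $t^2$. Thus $\partial c_1=-\lambda\cup c$, and $z=c_1\cup c'-\lambda\cup b$ is a $2$-cocycle with values in $E(1)$.

Since $g_i\in\G_0$, the character $\lambda$ is locally trivial at $\Sigma$ and at the old primes. There $c_1$ and $c'$ satisfy orthogonal conditions, so $z$ has invariant $0$. At the $i$-th new prime, $c'$ is a coboundary and $c=\partial x$ with $x=(g_i-1)^{-1}c(g_i)$. Write
$$z=(c_1-\lambda\cup x)\cup c'-\lambda\cup(b-x\cup c').$$
The first term is a coboundary. The cochain $b-x\cup c'$ is an unramified homomorphism with value $[c,c']_{g_i}$ at Frobenius. So, after normalizing the generators, the invariant of $z$ is $u_i[c,c']_{g_i}$ times a non-zero constant independent of $i$. The invariants add up to $0$.
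\end{proof}

\subsection{Choice of primes}\label{SS:primes}
Fix an open normal subgroup $G'$ of $G_\Q$, and an element $g_-\in\G_0$ acting trivially on the families considered. They will be specified in \S\,\ref{S:main}. Let $\mathcal H\subset\G$ consist of the sequences in $G'$ that act trivially on $V$ and on $\Q^{\rm ab}$ term by term. We need three more elements.
\begin{itemize}
\item The Lie algebra of the image of $G_\Q$ in $\GL(V)$ is reductive, with non-zero scalar centre. So some $g_{\rm sc}\in G'$ acts as a scalar and has $\epsilon(g_{\rm sc})\ne1$.
\item By Sen's theorem, the derived algebra contains over $\C_p$ an element with eigenvalues $\pm a_i$. Restriction to a solvable extension does not change the derived algebra. So there is $g_{\rm reg}\in G'\cap\G_0$, trivial on $\Q^{\rm ab}$ and generating a pro-$p$ group, whose eigenvalues on $V$ are distinct, close to $1$, and different from $1$.
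\item If $s\ge1$, take a sequence $\tau$ of inertia elements at $\ell_{1,M}$ with $\bc(\tau)=1+T_1$. Let $g_{\rm in}$ be the product of $\tau$ and its conjugate by a complex conjugation. Then $g_{\rm in}\in\G_0$ acts trivially on fixed representations, and $\bc(g_{\rm in})=(1+T_1)^2$.
\end{itemize}
The elements $g_{\rm sc}$ and $g_{\rm in}$ are central modulo $\mathcal H$. By Sah's lemma, applied to the first for the empty system and to the second otherwise, $\Sel$ and $\Sel^*$ inject into the equivariant homomorphisms on $\mathcal H$. For $\tau,\tau'\in\mathcal H$, the identity $\partial b=c\cup c'$ gives
\begin{equation}\label{E:comm}
[c,c']_{g[\tau,\tau']}-[c,c']_g=\langle c(\tau'),c'(\tau)\rangle-\langle c(\tau),c'(\tau')\rangle.
\end{equation}

\begin{prop}\label{P:move}
Let $y$ be good with no zero coordinate. Let $\W_1,\dots,\W_k$ be families such that the $2k$ representations $\W_{j,y}$ and $\W_{j,y}^\vee(1)$ are pairwise non-isomorphic. One can adjoin primes with Frobenius in $g_-g_{\rm in}[\mathcal H,\mathcal H]$, and map a plane linearly to the new variables, with the following property. On each punctured curve germ through the origin of the plane, $\Sel(\W_j,\cdot)$ vanishes for all $j$ with at most one exception. On a general line there is no exception.
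\end{prop}
\begin{proof}
By the injectivity above and Schur's lemma, the evaluations at elements of $\mathcal H$ span
$$\bigoplus_j{\rm Hom}(\Sel(\W_j,y),\W_{j,y})\oplus{\rm Hom}(\Sel^*(\W_j,y),\W_{j,y}^\vee(1)).$$
By \eqref{E:comm}, the pairings $[\,,]_g$ therefore span all $k$-tuples of bilinear forms. Since $\dim\Sel^*\ge\dim\Sel$, there are forms $\beta_j$ with zero left kernel. Choose primes and directions $u,u'$ giving the tuples $(\beta_j)$ and $(j\beta_j)$. By Lemma \ref{L:height}, $d\mathsf A_j(xu+x'u')$ is injective unless $x+jx'=0$. When it is injective, so is $\mathsf A_j$ on any punctured germ with that tangent.
\end{proof}
The functions $\bc(v)$ are constant on this plane, so all its points are good.

\begin{prop}\label{P:origin}\noindent
\begin{enumerate}
\item There is an admissible system with $s=1$ for which $\D$ has order $h$ at $0$.
\item Every admissible system is contained in an admissible system with the following properties, which persist when any one prime is removed. The function $\D$ has order $h$ at $0$, and its leading form is irreducible if $h>0$. The functions $\log\bc(v)$ are pairwise linearly independent.
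\end{enumerate}
\end{prop}
\begin{proof}
Start from the empty system. The pairing on $V$ is alternating, so the right sides of \eqref{E:comm} span the symmetric forms on $H^1_f(\Q,V)$. They are additive in products of commutators. Hence $[\,,]_g$ is non-degenerate for some $g\in g_{\rm reg}[\mathcal H,\mathcal H]$, and Lemma \ref{L:height} gives (1).

With several such primes we obtain a space of directions $u$ mapping isomorphically onto the symmetric forms. On it $\det d\mathsf A(u)$ has degree $h$, and vanishes only where the discriminant does. The discriminant is irreducible of degree $h$, so the two are proportional. By \eqref{E:normalg}, the first property in (2) holds in every admissible system containing these primes.

Next take $\tau\in G_{\Q(\mu_{p^\infty})}$ with Kummer coordinates $(x_v)\in\prod_v\Z_p(1)$, and adjoin a prime with Frobenius $g_{\rm reg}[g_{\rm sc},\tau]$. The exponent of $1+T$ in $\bc(v)$ is a fixed non-zero multiple of $x_v$. The two choices $x_v=1$ and $x_v=v$ give the second property. Finally, adjoin two copies of all these primes.
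\end{proof}

\begin{prop}\label{P:Koly}
Let $y$ be good with no zero coordinate and $\dim\Sel(\V,y)=1$. Let $g\in\G_0$ have $1$ as a simple eigenvalue on $\V_y$. One can adjoin a prime with Frobenius in $g\mathcal H$ such that $\partial\D'/\partial T\ne0$ at $(y,0)$.
\end{prop}
\begin{proof}
Let $c$ and $c'$ span $\Sel$ and $\Sel^*$. They induce non-zero homomorphisms from $\mathcal H$ to the one-dimensional $g$-coinvariants. After changing $g$ within $g\mathcal H$, both $c(g)$ and $c'(g)$ are non-zero in the coinvariants.

By reciprocity with $c'$, every Selmer class at $(y,0)$ is unramified at the new prime. So $\mathsf A$ is a $1\times1$ matrix. The local $H^2$ at the new prime is the space of coinvariants, and $\lambda\cup c$ is non-zero in it. Thus $c$ does not lift to first order in the direction $T$.
\end{proof}

\section{$p$-adic automorphic forms}\label{S:padic}
\subsection{Setting}
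Let $K$ be an imaginary quadratic field in which $p=\mathfrak p\bar{\mathfrak p}$ splits, with quadratic character $\eta_K$. Let $G_N={\rm U}(N,N)$, $H_N={\rm Res}_{K/\Q}\GL_N$ and $\nu={\rm N}_{K/\Q}\circ\det$. Put ${\rm m}(a)={\rm diag}(a,a^{*-1})\in G_N$.

At a neat level prime to $p$, let $\mathcal V_N$ be the Banach algebra of functions on the ordinary Igusa tower over a toroidal compactification, with coefficients in $\breve\OO[1/p]$. This tower has group $H_N(\Z_p)$. We recall the following from \cite{Hida,EHLS,EFMV}.
\begin{itemize}
\item[(P1)] An element $F$ is determined by its Fourier coefficients $F(\beta,u,g)$, and its norm is their supremum. Here $\beta\ge0$ is a $p$-integral hermitian matrix, $u\in H_N(\Z_p)$ and $g\in G_N(\A_f^p)$. For $\gamma\in H_N(\Z_{(p)})$ one has $F(\beta,\gamma u,{\rm m}(\gamma)g)=F(\gamma^*\beta\gamma,u,g)$. Cusp forms are those supported on $\beta>0$.
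\item[(P2)] A vector-valued $F$ has weight $\rho$ if $F(\beta,u,g)=\rho(u^*)F(\beta,1,g)$, and we then omit $u$. Nearly holomorphic forms of weight $\rho$ and Siegel level $\Gamma_0(p^a)$ embed $G_N(\A_f^p)$-equivariantly among these.
\item[(P3)] For continuous $\Phi$, multiplying the coefficients by $\Phi(u^*\beta u)$ preserves $\mathcal V_N$. For polynomial $\Phi$ this is a Maass-Shimura differential operator. Restriction to $G_a\times G_b\subset G_{a+b}$ sums the coefficients over the off-diagonal block of $\beta$.
\item[(P4)] The Siegel operator $UF(\beta,u,g)=F(p^2\beta,u,{\rm m}(p)^{-1}g)$ and the Frobenius lift $\Fr F(\beta,u,g)=F(p^{-2}\beta,u,{\rm m}(p)g)$ preserve $\mathcal V_N$. They satisfy $U(F\cdot\Fr F')=UF\cdot F'$.
\end{itemize}
Let $\mathcal S_\rho$ be the space of $p$-adic cusp forms of weight $\rho$.

The ordinary locus of the minimal compactification is affine, and subcanonical automorphic bundles have no higher direct images on it \cite[\S\,8.2]{Lan}. Every irreducible representation of $H_N(\mathbb F_p)$ in characteristic $p$ is algebraic. So the same vanishing holds for the sheaf attached to any finite representation of $H_N(\Z_p)$ over $\OO$. Together with the Hasse invariant and the density of polynomials on $H_N(\Z_p)$, this gives the following.
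\begin{itemize}
\item[(P5)] Cusp forms modulo $\varpi^a$ lift. Each element of $\mathcal S_\rho$ is a limit of classical cusp forms of the same level and of weights $\rho\nu^k$, where $k\to+\infty$ and $k\to0$ as weights. The coordinates of classical cusp forms of large weights span a dense subspace of the cusp forms in $\mathcal V_N$.
\end{itemize}

\subsection{Galois representations}\label{SS:Gal}
Let $\sigma$ be a holomorphic cuspidal representation of $G_N$, unramified at $p$, whose weight $(k_i;k_i')$ has all entries at least $2N$. By \cite{Mok,Car} it has a Galois representation $R_\sigma$ of $G_K$, normalized like $V$ and compatible with the local correspondence at split primes. It is crystalline at $\mathfrak p$ and $\bar{\mathfrak p}$, with positive Hodge-Tate weights $k_i-i+1$ at one and $k_i'-i+1$ at the other.

The eigenvalues of $U$ on $\sigma_p$ are among the numbers $p^{\sum(k_i+k_i')-N^2}\prod_{i\in I}x_i\prod_{i\notin I}x_i^{-1}$, where the $x_i$ are the Satake parameters and $|I|=N$. Suppose that one of them, $\alpha_\sigma$, is a unit. Then the Newton and Hodge polygons meet in the middle. Hence $\alpha_\sigma$ is simple, and the positive weights at $w\mid p$ are carried by a local subrepresentation $R_{\sigma,w}^+$. As characters of $G_{\Q_p}$,
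\begin{equation}\label{E:det}
\det R^+_{\sigma,\mathfrak p}\cdot\det R^+_{\sigma,\bar{\mathfrak p}}=\omega_\sigma(\epsilon)\,\epsilon^{-N(N-1)}\,{\rm ur}(\alpha_\sigma).
\end{equation}
Here $\omega_\sigma$ is the character of the scalars $\Z_p^\times\subset H_N(\Z_p)$ on the weight, and ${\rm ur}(x)$ is the unramified character with Frobenius value $x$.

No non-zero $G_K$-subrepresentation lies in both $R^+_{\sigma,\mathfrak p}$ and $R^+_{\sigma,\bar{\mathfrak p}}$. Indeed, the determinant of such a subrepresentation of dimension $d$ would be an algebraic Hecke character, of absolute value at most $q^{-d(N+1)}$ at a split prime $q$. But unitarity of $\sigma_q$ bounds each Frobenius eigenvalue below by $q^{-N}$.

\subsection{Ordinary functionals}
The base change $\Pi_K$ is cuspidal. By \cite{Mok} it descends to a holomorphic cuspidal representation $\pi$ of $G_n$. From now on $\rho$ is its weight, given by $k_i=k_i'=a_i+i-\frac12\ge n$. Thus $\rho_0=\rho\nu^{-n}$ is polynomial. By (H), the operator $U$ has a unit eigenvalue $\alpha$ on $\pi_p$, and \eqref{E:det} holds for $\pi$.

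Let $\M$ be the space of smooth functionals $\mu$ on the union of the $\mathcal S_\rho$ over all levels such that $\mu$ is bounded at each level, $\mu U=\alpha\mu$, and $\mu$ has the spherical Hecke eigenvalues of $\pi$ at almost all primes.

\begin{lemma}\label{L:ideal}
We have $\M\ne0$. Let $\M'\ne0$ be a $G_n(\A_f^p)$-subrepresentation of $\M$, and let $F\ne0$ be a $p$-adic form of trivial weight. Then $\mu(F\mathcal S_\rho)\ne0$ for some $\mu\in\M'$.
\end{lemma}
\begin{proof}
Fix a level and a component ${\rm Spec}\,\mathcal A$ of the minimally compactified ordinary locus modulo $\varpi$. The reduction $\mathcal S$ of $\mathcal S_\rho$ on it is a finite $\mathcal A$-module. Replace $U$ and $\Fr$ by powers, so that $\Fr$ is the relative Frobenius over a finite field $\mathbb F_q$ of definition.

Filter $\mathcal S$ by degree in a set of generators. By (P4), $U$ takes degree $d$ to degree at most $d/q+O(1)$, as in \cite{And}. So $\lim U^{j!}$ exists on $\mathcal S_\rho$ and has finite rank. Its image contains a vector of $\pi$, and so carries an eigenfunctional with the same eigenvalues. Averaging extends this functional to all levels. Hence $\M\ne0$.

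For the second claim, scale $F$ so that its reduction $\bar F\in\mathcal A$ on some component is non-zero. The group $G_n(\A_f^p)$ is transitive on components, so some $\mu\in\M'$ has non-zero reduction $\bar\mu$ on $\mathcal S$ after scaling. Suppose $\bar\mu(\bar F\mathcal S)=0$. Since $U^j(\bar Fa)\,x=U^j(\bar Fa\,\Fr^jx)$, the functional $\bar\mu$ kills $\mathfrak j\mathcal S$, where $\mathfrak j=\sum_jU^j(\bar F\mathcal A)$ is an ideal.

Away from the boundary, $U$ is the Cartier operator for the volume form $\bigwedge dq_{ij}/q_{ij}$, which is nowhere zero on the Igusa cover. So $U^j$ generates ${\rm Hom}(\Fr^j_*\mathcal A,\mathcal A)$ there. At any interior point, $\bar F$ belongs to a basis of the free module $\Fr^j_*\mathcal A$ once $j$ is large. Hence $\mathfrak j$ has no interior zero.

The coordinates of $x\in\mathcal S$ are functions on a finite cover that vanish on the boundary. So those of $\Fr^jx$ lie in arbitrarily high powers of $\mathfrak j$. By the Artin-Rees lemma, $\Fr^jx\in\mathfrak j\mathcal S$ for large $j$. Then $\bar\mu(x)=\bar\mu(U^j\Fr^jx)=0$ for all $x$, a contradiction.
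\end{proof}

\section{The tower of pullbacks}\label{S:tower}
\subsection{Siegel Eisenstein series}
Let $m$ be prime to the discriminant of $K$, and put $\xi_t=\bc|\cdot|^t$ for $t\in\Z$. We consider sections on $G_N(\A_f^p)$ that transform under the Siegel parabolic by $\xi_t(\nu(a))$, and have the form $f\otimes f_m$. Here $f$ is an $\breve\OO$-linear combination of translates of the spherical vector by elements prime to $m$. The section $f_m$, at the primes $\ell\mid m$, has values in $\breve\OO[\Gamma_m]$, and its restriction to $\prod G_N(\Z_\ell)$ is independent of $t$.

For $t>N$, take the spherical vector at $p$ and form the holomorphic Eisenstein series of weight $\nu^t$. Multiply it by
$$c_N\prod_{j=0}^{N-1}z(2t-j),\qquad z(k)=\frac{(k-1)!}{(2\pi i)^k}L^{(m)}(k,\bc^2\eta_K^k),$$
and call the result $E_t$. For a suitable constant $c_N$, independent of $t$ and $m$, its coefficient at $\beta>0$ is $(\det\beta)^{2t-N}\prod_v\mathcal W_{\beta,v}(g)$ \cite[\S\S\,13, 18, 19]{Shi}. Here $\mathcal W_{\beta,v}$ is the local Whittaker integral. For $v\nmid m$ it is normalized so that the spherical vector gives the Siegel polynomial $F_{\beta,v}(\bc(v)^2v^{-2t})$.

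For $v\ne p$, the integral $\mathcal W_{\beta,v}(g)$ is a Laurent polynomial in $v^{-t}$ \cite{Kar} with coefficients in $\breve\OO[\Gamma_m]$. Write $\det\beta=p^dx$ with $x$ a $p$-adic unit. For any $t\in\Z$, put
\begin{equation}\label{E:coef}
\mathcal E^\circ_t(\beta,g)=\bc(p)^{2d}x^{2t-N}\prod_{v\ne p}\mathcal W_{\beta,v}(g).
\end{equation}
This is integral, and uniformly continuous in the weight $t$. The functional equation $F_{\beta,p}(X)=(p^NX)^dF_{\beta,p}(p^{-2N}X^{-1})$ \cite[\S\,2]{Ike2} shows that it agrees with the coefficient of $E_t$ modulo $p^{2t-2N}$.

The constant term formula gives the singular coefficients:
\begin{equation}\label{E:const}
E_t({\rm diag}(0,\beta'),g)=c_Nc_{N-1}^{-1}\,z(2t-N+1)\,E'_t(\beta',1),
\end{equation}
where $E'_t$ is the series on $G_{N-1}$ attached to the restriction of the $g$-translate of the section.

Fix a prime $q_0\nmid pm$ unramified in $K$. By the Kummer congruences, $(1-q_0^k\bc(q_0)^{-2}\eta_K(q_0)^k)z(k)$ lies in $\breve\OO[\Gamma_m]$, and it converges when $k\to+\infty$ and $k$ converges as a weight. Multiply $E_t$ by these $N$ factors, and let $t\to+\infty$ with $t\to n$ as weights. The limit is a $p$-adic form $\mathcal E$ of weight $\nu^n$, bounded independently of $m$. At a good point we take $q_0$ non-exceptional, so that the extra factors are non-zero there.

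For $\gamma\in H_N(\Q)$, whenever both indices are $p$-integral, we have
\begin{equation}\label{E:equiv}
\mathcal E(\gamma^*\beta\gamma,{\rm m}(\gamma)^{-1}g)=\xi_n(\nu(\gamma))^{-1}\mathcal E(\beta,g),
\end{equation}
with $\xi_n$ evaluated in $\A_f^p$. For $\beta>0$ this follows from \eqref{E:coef}. For singular $\beta$, use (P1) to reduce to $\beta={\rm diag}(0,\beta')$ with $\beta'>0$ and to $\gamma$ preserving the radical, and apply \eqref{E:const}.

\subsection{Main results}\label{SS:tower}
Let $N=2n+r$ with $r\ge0$. Embed $G_{n+r}\times G_n$ in $G_N$, and write $\beta=\left(\begin{smallmatrix}\beta_1&B\\B^*&\beta_2\end{smallmatrix}\right)$. Call $f_m$ \emph{open} if, at each $\ell\mid m$, it is $G_n(\Z_\ell)$-invariant and supported on the open orbit of $G_{n+r}\times G_n$. This orbit consists of the Lagrangians meeting the space of $G_n$ trivially.

Let $\Phi(B)$ be a continuous function on matrices over $\OO_K\otimes\Z_p$, supported on those with a left inverse, such that $\Phi(Bu)=\rho_0(u^*)\Phi(B)$. The restriction of $\Phi\mathcal E$ has weight $\rho$ in the second variable. It is cuspidal in that variable, because $\beta\ge0$ and the injectivity of $B$ force $\beta_2>0$. Applying $\mu\in\M$ gives an element $\E_r$ of $\mathcal V_{n+r}[\Gamma_m]$:
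\begin{equation}\label{E:pull}
\E_r(\beta_1,u,g_1)=\nu(u)^n\,\mu\Big((\beta_2,g_2)\mapsto\sum_B\Phi(u^*B)\,\mathcal E(\beta,(g_1,g_2))\Big).
\end{equation}
Fix a system, a good point $y$, and a non-zero subrepresentation $\M'\subset\M$. We say that \emph{stage $r$ vanishes at $y$} if $\|\E_r(y)\|=0$ for every fixed $f$, every $\mu\in\M'$, every sequence of open $f_{m_M}$, and every bounded sequence $\Phi_M$. Put
$$X=\bigoplus_{i=0}^{r-1}\bc\epsilon^{-i},\qquad X'=\bigoplus_{i=1}^r\bc^{-1}\epsilon^i,\qquad R_r=V\oplus X\oplus X'.$$

\begin{prop}\label{P:eigen}
At almost all split primes, $\E_r$ is a Hecke eigenform with Galois representation $R_r$. It is an eigenvector for $U$ and for $\Z_p^\times$, and the right side of \eqref{E:det} formed from its eigenvalues is $(\det V^+\det X)^2$. If stage $r-1$ vanishes at $y$, the singular coefficients of $\E_r$ tend uniformly to $0$ at $y$.
\end{prop}
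\begin{proof}
The stabilizer of the open orbit is the fibre product of $G_n$ with the parabolic of $G_{n+r}$ having Levi factor $H_r\times G_n$. It acts on the section through $\xi_n\circ\nu$ on $H_r$. The orbit is dense, so a Hecke operator of $G_{n+r}$ acts on the spherical section through its Satake transform to this Levi factor. This adds to the parameter of $\pi$ the characters $\bc|\cdot|^{1/2-i}$ for $1\le i\le r$, and their inverses.

Apply \eqref{E:equiv} with $\gamma={\rm diag}(p1_{n+r},p^{-1}1_n)$. It shows that $U$ in the first variable equals $\bc(p)^{2r}U$ in the second, so $U\E_r=\alpha\bc(p)^{2r}\E_r$. By \eqref{E:pull}, a scalar $x\in\Z_p^\times$ acts by $\omega_\pi(x)x^{2nr}$. The second claim follows from the identity $2nr-(n+r)(n+r-1)=-n(n-1)-r(r-1)$.

By (P1), we may assume that a singular $\beta_1$ has zero first row. Then so does $\beta$. By \eqref{E:const}, the coefficient is a bounded multiple of a coefficient of some $\E_{r-1}$, formed with $B'\mapsto\Phi(u^*\binom0{B'})$. The restriction of an open section is open. Away from $m$, the Iwasawa decomposition shows that only finitely many $f$ occur, up to unit factors and translations in the first variable. This gives the uniformity.
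\end{proof}

Let $\mathcal N_\Pi\subset\mathcal S_\rho$ be spanned by the nearly holomorphic cusp forms lying in representations with base change $\Pi_K$.

\begin{prop}\label{P:bottom}
Stage $0$ vanishes at $y$ if $\bt(y)=0$, or if $\M'$ annihilates $\mathcal N_\Pi$.
\end{prop}
\begin{proof}
For $r=0$ we have $\Phi(B)=\rho_0(B^*)w$ on invertible $B$, for a vector $w$. The open orbit is a copy of $G_n$. Open sections are integral combinations of first-variable translates of the characteristic function $f_m^0$ of $\prod G_n(\Z_\ell)$. So we may take $f_m=f_m^0$, whose doubling integral against spherical vectors is $1$.

Since $\mu U=\alpha\mu$, we may impose $\beta_2\equiv0\bmod p$. Then $\det\beta$ is a unit. Restricted to these $\beta$, the coefficients \eqref{E:coef} are those of the holomorphic Eisenstein series at the centre, with the section at $p$ supported in the big cell whose Fourier transform is this cut-off \cite{Shi,EHLS}. As $\rho_0$ is polynomial, the pullback is nearly holomorphic. It lies in a finite-dimensional space independent of $m$.

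A fixed Hecke operator, which does not change the value of $\mu$, projects the second variable onto the generalized eigenspace of $\pi$. This eigenspace lies in $\mathcal N_\Pi$, by strong multiplicity one and the cuspidality of $\Pi_K$. This settles the second case.

By the doubling identity, the projection at a character $\chi$ equals
$$L^{(m)}(\tfrac12,\Pi\otimes\chi)\,L^{(m)}(\tfrac12,\Pi\otimes\eta_K\chi)\sum_iZ_i(\chi)\,\varphi_i'\otimes\varphi_i.$$
The $\varphi_i,\varphi'_i$ are fixed forms. Each $Z_i$ is a finite product of rational functions of single values $\chi(v)$, independent of $m$. Their poles are algebraic. None is at $1$, because the local integrals of tempered representations converge at the centre \cite{Yam}. So the $Z_i$ are regular at $y$. Clear denominators, and apply Proposition \ref{P:MT} to $\Pi$ and $\Pi\otimes\eta_K$.
\end{proof}

Let $k$ be a large multiple of $p-1$. Let $\sigma$ be a holomorphic cuspidal representation of $G_n$ of weight $\rho\nu^k$, unramified at $p$.

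\begin{prop}\label{P:top}
There are bounded elements $\vartheta_m\in\C_p[\Gamma_m]$, for $m$ prime to a fixed integer, with the following properties.
\begin{enumerate}
\item $\chi(\vartheta_m)=Z(\chi)L^{(m)}(k,R_\sigma\otimes\chi)$. Here $Z(\chi)$ depends only on the values of $\chi$ at finitely many fixed primes, and $Z(1)\ne0$.
\item For each $\M'\ne0$ and $\delta>0$ there is $r$ such that, for every system and every good $y$ with $\|\vartheta(y)\|\ge\delta$, stage $r$ does not vanish at $y$.
\end{enumerate}
\end{prop}
We prove this in \S\,\ref{S:top}. It is important that $r$ does not depend on the system.

\section{From the tower to Selmer classes}\label{S:Ribet}
Let $\mathcal L_r(K)$ be the set of families
$$V(j)\otimes\eta\bc^{-1}\quad(0\le j<r),\qquad E(j)\otimes\eta\bc^{-2}\quad(0<j<2r),\qquad\eta\in\{1,\eta_K\}.$$

\begin{prop}\label{P:Ribet}
Let $y$ be good. Suppose that stage $0$ vanishes at $y$ and stage $r$ does not. Suppose that each exceptional prime $v\ne p$ splits in $K$, and that $\M'$ is $\Pi_v$-isotypic at $v$. Then $\Sel(\W,y)\ne0$ for some $\W\in\mathcal L_r(K)$.
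\end{prop}

We may take $r$ minimal. We first control the level at exceptional primes.

\begin{lemma}\label{L:new}
One can choose $\E_r$ with $\|\E_r(y)\|\ne0$ which is fixed by the mirahoric subgroup $K_1(v^{c_v})$ at every exceptional $v\ne p$. Here $c_v$ is the conductor exponent of $\Pi_v$.
\end{lemma}
\begin{proof}
At $v$ all groups are general linear. Let $I(s)=|\det|^s\times|\det|^{-s}$ be the normalized degenerate principal series of $G_N(\Q_v)$. Since $\chi_y(v)=1$, our sections specialize to $s=-r/2$.

With $v^{-s}$ as a variable, $I(s)$ and $I(-s)$ are generically irreducible and isomorphic. So their spherical vectors generate isomorphic modules. The spherical vector generates $I(r/2)$ \cite{Zel}. By Nakayama's lemma, the fibre of that module at $s=-r/2$ is $I(r/2)$. Therefore, modulo sequences vanishing at $y$, the map $(f,\mu)\mapsto\E_r$ factors at $v$ through copies of the $G_n$-coinvariants of $I(r/2)\otimes\Pi_v$.

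Filter $I(r/2)$ by orbits. A non-open orbit gives a representation of $G_n(\Q_v)$ induced from a parabolic of type $(a,2n-a-b,b)$ with $a+b>0$. The outer blocks act by $|\det|^{r+a/2}$ and $|\det|^{-r-b/2}$. By second adjointness and Casselman's criterion, it has no homology against the tempered representation $\Pi_v$. So the coinvariants come from the open orbit, and equal
$$|\det\nolimits_r|^{r/2}\times\Pi_v\times|\det\nolimits_r|^{-r/2}.$$
This is a quotient of the standard module induced from $\Pi_v$ and $2r$ unramified characters. That module has a $K_1(v^{c_v})$-fixed vector \cite{JPSS}. The segments of $\Pi_v$ are unlinked. So every constituent other than the Langlands quotient arises by first merging one of the characters with another segment, and has larger conductor. The fixed vector therefore survives in the Langlands quotient, and generates the module.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Ribet}]
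\emph{Step 1: Hecke algebras.} Take $\E_r$ as in Lemma \ref{L:new}, and let $\Sigma$ contain its fixed bad primes. By Proposition \ref{P:eigen} and (P5), its $M$-th term at $y$ is a cuspidal eigenform modulo a power of $\varpi$ tending to infinity. Its norm is bounded below.

Consider the closed $\OO$-algebra generated by the good split Hecke operators, $U$ and $\Z_p^\times$, acting on the cusp forms of this level. By (P5) it is compact. Let $\mathbb T_M$ be its local factor at our eigenform. We obtain continuous maps $\mathbb T_M\to\OO/\varpi^{a(M)}$ with $a(M)\to\infty$. Moreover $\mathbb T_M\subset\prod_\sigma\overline\Q_p$, where $\sigma$ runs over representations of $G_{n+r}$ as in \S\,\ref{SS:Gal} with $\alpha_\sigma$ a unit. The characteristic polynomials of $\prod R_\sigma$ have coefficients in $\mathbb T_M$, and map to those of $R_r$.

Let $\mathbb B_M\subset\prod\End(R_\sigma)$ be the closed $\mathbb T_M$-algebra generated by $G_K$. The residual semisimplification is fixed, and the number of ramified primes is bounded. So $G_K$ acts through a group with boundedly many topological generators. By the Cayley-Hamilton identity and Shirshov's theorem, $\mathbb B_M$ is spanned over $\mathbb T_M$ by boundedly many group elements.

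\emph{Step 2: a valuation ring.} Let $\mathbb T$ and $\mathbb B$ be the ultraproducts, and let $\mathfrak P$ be the kernel of the limit map $\mathbb T\to\OO$. Then $\mathbb B$ is finite over $\mathbb T$, and $\mathbb B/(\mathfrak P,\varpi^a)$ equals $\mathbb B_M\otimes_{\mathbb T_M}\OO/\varpi^a$ for almost all $M$. Consequently, extensions of finite $\mathbb B\otimes_{\mathbb T}E$-modules are given by limit cocycles.

A minimal prime below $\mathfrak P$ lifts to the ultraproduct of the rings $\prod_\sigma\overline\Q_p$. So it comes from an ultrafilter on the pairs $(M,\sigma)$. Let $\mathbb F$, $R$ and $R_w^+$ be the corresponding ultraproducts of $\overline\Q_p$, $R_\sigma$ and $R^+_{\sigma,w}$. Choose a valuation ring $\mathfrak O$ of $\mathbb F$ dominating the image of $\mathbb T_{\mathfrak P}$. It is henselian, since $\mathbb F$ is algebraically closed. As $\mathbb B$ is finite, $R$ has a stable free $\mathfrak O$-lattice $L_0$. Its reduction has semisimplification $R_{r,y}$, extended to the residue field.

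\emph{Step 3: local structure.} By \eqref{E:det} and Proposition \ref{P:eigen}, the reduction of $\det R^+_{\mathfrak p}\det R^+_{\bar{\mathfrak p}}$ is $(\det V^+\det X)^2$. Compare crystalline Frobenius eigenvalues. If $\chi_y(p)$ is transcendental, the equality persists when it is replaced by $1$. The eigenvalues on $X$, $V$ and $X'$ then have complex absolute values $\ge1$, $p^{-1/2}$ and $\le p^{-1}$ respectively. So the reduction of each $R_w^+$ contains all of $X$ and none of $X'$. Comparing Hodge-Tate weights, its other constituents are those of $V^+$. For the same reasons, $X\oplus V^+$ and $X'\oplus V/V^+$ have no common local constituent.

Let $w$ lie above an exceptional $v\ne p$. Each $R_\sigma$ has conductor exponent at most $c_v$ at $w$, and the same Swan conductor as $V$. So $\dim R^{I_w}\ge2r+\dim V^{I_w}$. The right side is the dimension of the invariants of $R_{r,y}$. Invariants can only grow under reduction and semisimplification. Hence taking $I_w$-invariants is exact on all subquotients of reductions of lattices in $R$.

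\emph{Step 4: the lattice.} Assume that all Selmer groups of $\mathcal L_r(K)$ vanish at $y$. Consider a subquotient $0\to Y\to Z\to\psi\to0$ of such a reduction, where $\psi$ occurs in $X$, and $Y$ is $V$ or occurs in $X'$. By Step 3 its class satisfies the local condition above $p$. At exceptional $v\ne p$ it is unramified, hence locally trivial. At the other primes of $\Sigma$ the local $H^1$ vanishes by transcendence. These conditions are defined over $E$. By Step 2 and Shapiro's lemma, the class lies in a scalar extension of two of our Selmer groups. So the extension splits.

Lift to $\mathfrak O\mathbb B$ the idempotent of its semisimple quotient belonging to the constituents of $X$, and call the lift $e_X$. Put $L=\mathfrak O\mathbb B\,e_XL_0\ne0$. By the splitting just proved, we can reorder a composition series of its reduction $\bar L$ so that the constituents from $X$ form a submodule. This submodule contains $e_X\bar L$, which generates $\bar L$. So all constituents of $\bar L$ occur in $X$.

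By Step 3, $L$ has zero image in $R/R_w^+$ for both $w\mid p$. Stability under $G_K$ can be tested on boundedly many generators. By {\L}o\'s's theorem, some $R_\sigma$ has a non-zero subrepresentation contained in both $R^+_{\sigma,w}$. This contradicts \S\,\ref{SS:Gal}.
\end{proof}

\section{Proof of main results}\label{S:main}
Fix an admissible system. We first make some auxiliary choices.

For any $K$ there is $\sigma$ as in Proposition \ref{P:top} with $\|\vartheta(0)\|\ne0$. Indeed, the product of the Euler polynomials $\det(1-{\rm Frob}_\ell\,|\,{\rm Ind}_K^\Q R_\sigma)$ over $\ell\mid m_M$ is the eigenvalue of an integral Hecke operator. If it tended to $0$ for every $\sigma$, these operators would tend pointwise to $0$ on $\mathcal S_\rho$, by (P5). By admissibility they do not do so on $\pi$.

Given a finite set of primes, choose two different fields $K,K'$ in which these primes and $p$ split. Choose $\sigma,\sigma'$ as above. Then twist both by a quadratic Dirichlet character that is trivial at the $\ell_{i,M}$ for almost all $M$, and whose conductor is odd and prime to all the fixed data. Let $\vartheta,\vartheta'$ belong to the twists. They are still non-zero at $0$.

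Let $g_-$ be a pro-$2$ inertia element on which the twisting character is $-1$. Let $G'$ be an open normal subgroup acting trivially modulo the maximal ideal on lattices in ${\rm Ind}\,R_\sigma$ and ${\rm Ind}\,R_{\sigma'}$. By Proposition \ref{P:top}(1), adjoining a prime with Frobenius in $g_-G'$ multiplies $\vartheta$ and $\vartheta'$ by units at $T=0$. All primes adjoined below by means of Propositions \ref{P:move} and \ref{P:Koly} are of this kind.

\begin{lemma}\label{L:iso}
The space $\M$ is $\Pi_v$-isotypic at each split $v\ne p$.
\end{lemma}
\begin{proof}
It suffices to show that the annihilator $\M'$ of $\mathcal N_\Pi$ is zero. Suppose not. Use a system as in Proposition \ref{P:origin}(2). Take a good point $y$ near $0$, with no exceptional prime and no zero coordinate. Let $r$ be given by Proposition \ref{P:top} for $\delta=\|\vartheta(0)\|$.

Proposition \ref{P:move} applies to $\mathcal L_r(K)$. It gives a larger system and a point $y'$ near $(y,0)$ where all these Selmer groups vanish. Since $\|\vartheta(y')\|=\delta$, stage $r$ does not vanish at $y'$. Stage $0$ vanishes by Proposition \ref{P:bottom}. This contradicts Proposition \ref{P:Ribet}.
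\end{proof}

\begin{prop}\label{P:supp}
Consider our system, possibly with further primes adjoined. Let $y$ be good with no zero coordinate, and let its exceptional primes split in $K$ and $K'$. Suppose that $\|\vartheta(y)\|$ and $\|\vartheta'(y^{-1})\|$ are non-zero. If $\bt(y)=0$, then $\Sel(\V,y)\ne0$.
\end{prop}
\begin{proof}
Suppose $\Sel(\V,y)=0$. Then also $\Sel(V\otimes\bc,y)=0$. Let $r$ be the larger of the integers given by Proposition \ref{P:top} for $(K,y)$ and $(K',y^{-1})$, with $\M'=\M$.

Let $\mathcal L$ be $\mathcal L_r(K)$ with $\V$ removed. Let $\mathcal L'$ be obtained from $\mathcal L_r(K')$ by removing $\V$ and inverting $\bc$. These sets are disjoint. Their union satisfies the hypothesis of Proposition \ref{P:move}: duality reverses the Tate twists, and $\eta_K\ne\eta_{K'}$. Adjoin primes as in that proposition.

By \eqref{E:norm}, the new $\bt$ vanishes at the origin of the plane, hence on a curve germ in it. Let $y'$ be a point of this germ near the origin. By \eqref{E:FE}, $\bt$ also vanishes at $y'^{-1}$. The norms of $\vartheta$ and $\vartheta'$ have not changed, so the same $r$ serves. The Selmer groups of $V\otimes\bc^{\pm1}$ still vanish at $y'$.

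Apply Propositions \ref{P:bottom} and \ref{P:Ribet}, with Lemma \ref{L:iso}, to $(K,y')$ and to $(K',y'^{-1})$. Each of $\mathcal L$ and $\mathcal L'$ then has a member with non-zero Selmer group at $y'$. But Proposition \ref{P:move} allows only one such family.
\end{proof}

\begin{thm}\label{T:MC}
Assume Hypothesis (H). For every admissible system, $\bt$ and $\D$ generate the same ideal in the localization of $\Lambda$ at $(T_1,\dots,T_s)$.
\end{thm}
\begin{proof}
We may work with analytic germs at $0$. By \eqref{E:norm} and \eqref{E:normalg}, we may assume that the system is as in Proposition \ref{P:origin}(2).

Remove the $i$-th prime, and apply Proposition \ref{P:supp} at a general point near $0$, where $\D\ne0$. With \eqref{E:norm}, this shows that $T_i\nmid\bt$.

Let $Y$ be an irreducible component of $\{\bt=0\}$ at $0$. At most one $\bc(v)$ is identically $1$ on $Y$, and we choose $K$ and $K'$ split at that $v$. Proposition \ref{P:supp}, applied on a generic curve in $Y$, gives $Y\subset\{\D=0\}$. If $h=0$, the theorem follows. Otherwise $\D$ is irreducible, so
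$$\bt=\text{unit}\cdot\D^e$$
for some $e\ge0$. It remains to show that $e=1$.

Take a generic curve in $\{\D=0\}$, with $K$ and $K'$ chosen as before. On it $T_1$ is not constant, and $d\D$ is not identically zero. Let $a$ be an eigenvalue of $g_{\rm reg}$. The function $(1+T_1)^2$ takes all values near $1$ on the curve. By uncountability, there are a small non-zero $x\in\Z_p$ and a good point $y$ of the curve near $0$ such that
$$(1+y_1)^2=a^x,\qquad d\D(y)\ne0,$$
and no coordinate of $y$ is zero. Then $\Sel(\V,y)$ has dimension one.

The element $g=g_-\,g_{\rm reg}^x\,g_{\rm in}$ has $1$ as a simple eigenvalue on $\V_y$. Near $y$, the function $P=\det(1-g\,|\,\V)$ is a unit times $T_1-y_1$. It is prime to $\D$ there, since $\{\D=0\}$ is smooth at $y$ and contains the curve.

Adjoin a prime as in Proposition \ref{P:Koly}. Then $\{\D'=0\}$ is smooth at $(y,0)$. By \eqref{E:norm}, $T\nmid\bt'$. Apply Proposition \ref{P:supp} on generic curves in the components of $\{\bt'=0\}$ through $(y,0)$. It shows that $\bt'=\text{unit}\cdot\D'^{e'}$ near $(y,0)$, for some $e'$. Setting $T=0$ and using \eqref{E:norm} and \eqref{E:normalg}, we find
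$$P\,\D^e=\text{unit}\cdot(P\,\D)^{e'}.$$
The exponent of $P$ gives $e'=1$, and hence $e=1$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{T:1} and Corollary \ref{C:1}]
For $s=1$, the coefficients of $\bt$ are the limits of the $\delta_k(\ell_M)$. By Theorem \ref{T:MC}, $\bt$ has order at least $h$. The ultrafilter was arbitrary, so Theorem \ref{T:1}(1) follows. For the system of Proposition \ref{P:origin}(1), $\bt$ has order exactly $h$. Passing to a subsequence gives Theorem \ref{T:1}(2).

Keep this last system. The value $\bt(0)$ is a non-zero multiple of $L(\frac12,\Pi)$, which gives Corollary \ref{C:1}(1). Comparing leading terms in \eqref{E:FE} gives (2). Finally, $\bt(\zeta-1)\ne0$ for some $p$-power root of unity $\zeta\ne1$. The corresponding characters modulo $\ell_M$ satisfy (3) for almost all $M$.
\end{proof}

\section{Non-vanishing of the tower}\label{S:top}
It remains to prove Proposition \ref{P:top}. We show that certain coefficients of $\E_r$ are values of $\mu$ on products of theta series with a doubling kernel. The kernel is non-zero because it detects $\sigma$, and the theta series are plentiful enough for Lemma \ref{L:ideal} to apply.

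\subsection{The doubling kernel}
Put $t=n+k$. On $G_{2n}$, take a section $f'\otimes f_m^0$. At $p$, take a section supported in the big cell, whose Fourier transform $\phi_p$ is supported on integral matrices and invariant under $H_n(\Z_p)$ in the second variable. The normalized Eisenstein series has coefficients $\Psi(\beta)\mathcal E_t^\circ(\beta,g)$, where
$$\Psi(\beta)=\phi_p(\beta)\,(\bc(p)^{-2}p^{2k})^{{\rm ord}_p\det\beta}.$$
The function $\Psi$ is continuous and vanishes on singular matrices. Fix an index $\beta_1'$ and a vector $w$. For any integer $t'$, put
$$\Xi_{t'}(\beta_2',g)=\sum_{B'}\Psi(\beta')\,\rho_0(B'^*)w\;\mathcal E^\circ_{t'}(\beta',(1,g)).$$
Then $\Xi=\Xi_t$ is a bounded element of $\mathcal N[\Gamma_m]$, where $\mathcal N$ is a fixed finite-dimensional space of nearly holomorphic forms of weight $\rho\nu^k$. Moreover $\Xi_{t'}\to\Xi$ as $t'\to t$ in the sense of weights, uniformly in $m$.

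Let $\vartheta_m$ be the Petersson product of $\Xi$ with a fixed holomorphic vector of $\sigma$. The doubling identity gives the formula in Proposition \ref{P:top}(1). We check that the data can be chosen with $Z(1)\ne0$.
\begin{itemize}
\item At a finite prime, a section supported in a small part of the open orbit has non-zero local integral. Away from $p$, every section is a combination of translates of the spherical vector, because $t$ is large.
\item At $p$, we take the support inside the big cell, average over $H_n(\Z_p)$, and translate by a power of ${\rm m}(p)$ to make the support of $\phi_p$ integral.
\item At infinity, the holomorphic representation of weight $\nu^t$ restricts to $G_n\times G_n$ as a sum of products of holomorphic discrete series, indexed by the polynomial representations of $H_n$. Our vector has a non-zero component in the summand indexed by $\rho_0$. Sections are real analytic, so this component restricts to a non-zero matrix coefficient of $\sigma_\infty$ on the open orbit. Schur orthogonality applies.
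\end{itemize}
Finally, we choose $\beta_1'$, and translate $f'$ in the first variable, so as to pick out a non-zero Fourier coefficient.

\subsection{Fourier-Jacobi coefficients}
For $4\mid e$ there is an even unimodular positive hermitian matrix $S$ of size $e$ over $K$ (see \cite{DK}). Let $\omega$ be its Weil representation, for the Jacobi group $J$ of $G_{2n}$ inside $G_{e+2n}$. Put
$$\beta=\begin{pmatrix}S&Sx\\x^*S&x^*Sx+\beta'\end{pmatrix},\qquad\beta'>0.$$

\begin{lemma}\label{L:FJ}
Let $\phi$ be a Schwartz function away from $p$. There are a fixed $f$, open sections $f_m$, and a constant $c\ne0$ independent of $m$, such that
$$\mathcal E_n^\circ(\beta,g)=c\cdot\omega(g)\phi(x)\cdot\mathcal E^\circ_{n-e/2}(\beta',g)$$
for $g\in G_{2n}(\A_f^p)$. Here the left side belongs to $f\otimes f_m$, and the right side to $f'\otimes f_m^0$.
\end{lemma}
\begin{proof}
This is the local form of Ikeda's computation \cite{Ike1}. Let $w_e$ be the Weyl element of $G_e$. Integrate a section over $w_e$ times the centre of $J$, against the character defined by $S$. The resulting function on $J$ is a sum of functions $j\mapsto\omega(j)\phi(0)f''(j)$, where $f''$ is a section on $G_{2n}$ for $\xi_{n-e/2}$. This defines a $J$-equivariant map to the tensor product. If the image is $\phi\otimes f''$, Fourier inversion shows that the Whittaker integral at $\beta$ is $\phi(x)$ times that of $f''$ at $\beta'$. These identities hold in the range of convergence, and extend by continuation.

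Since $S$ is unimodular, the spherical vector maps to a multiple of the product of the spherical vectors. In our normalization the multiple is $1$, because both Siegel polynomials are $1$ for unimodular $\beta'$. The Heisenberg group acts irreducibly on $\omega$. So a fixed combination $f$ of $J$-translates maps to $\phi\otimes f'$.

At $\ell\mid m$, take the section supported on the $J(\Z_\ell)$-orbit of $w_e$, with value $f_m^0(j)$ at $w_ej$. It is integral and open, and it maps to the product of the spherical Schwartz function and $f_m^0$. The remaining factors of \eqref{E:coef} agree up to a power of $\det S$.
\end{proof}

We also use the solution of the basis problem in the convergent range. Let $\tau$ be a polynomial representation and let $e$ be large. Then every cusp form on $G_n$ of weight $\tau\nu^{e/2}$ and level prime to $p$ is a linear combination of the theta series
\begin{equation}\label{E:thetaser}
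\sum_x\omega(g)\phi(x)Q(x)\,q^{x^*Sx}.
\end{equation}
Here $x$ runs over $p$-integral matrices, and $Q$ is a pluriharmonic polynomial of type $\tau$. Indeed, by the inner product formula \cite{Li}, no cusp form is orthogonal to all of these series. In large weight a Hecke operator projects onto the cusp forms, and it preserves their span.

\subsection{Proof of Proposition \ref{P:top}(2)}
Fix $j$ such that $\End(\rho)\nu^j$ is polynomial. Fix $S_0$ of size $4n$. Let $\Theta_0$ be a series \eqref{E:thetaser} for $S_0$ in which $Q$ is replaced by the following function $Q_0$. It equals $\nu(x_0)^{-j}$ if the top $n\times n$ block $x_0$ of $x$ is invertible at $p$, and $0$ otherwise. As a limit of nearly holomorphic theta series, $\Theta_0$ is a $p$-adic form of weight $\nu^{2n-j}$. By shrinking the support of $\phi$, we can make it non-zero on any given component.

Let $0\ne\Xi'\in\mathcal N$, and choose $\Theta_0$ with $\Theta_0\Xi'\ne0$. By affineness, cusp forms generate each automorphic bundle on the interior of the ordinary locus. So some cusp form of the dual weight pairs with $\Theta_0\Xi'$ to a non-zero form of trivial weight. Lemma \ref{L:ideal} then gives $\mu\in\M'$ and a $p$-adic cusp form $F$ of weight $\End(\rho)\nu^{j-2n-k}$ such that $\mu(F\Theta_0\Xi')\ne0$. Since $\mathcal N$ is finite-dimensional, there are finitely many triples $(\mu,F,\Theta_0)$ and a constant $c_0>0$ with
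$$\max|\mu(F\Theta_0\Xi')|\ge c_0\|\Xi'\|\qquad(\Xi'\in\mathcal N).$$

The condition $\|\vartheta(y)\|\ge\delta$ bounds $\|\Xi(y)\|$ below. By (P5), approximate each $F$ by a classical cusp form $F'$ of the same level and of weight $\End(\rho)\nu^{j+e_1/2}$. Here $e_1$ is large and $e_1/2$ is close to $-2n-k$ as a weight, so $4\mid e_1$. Put $r=4n+e_1$. Then $n-r/2$ is close to $t$. If the approximations are close enough, in terms of $\delta$ and the fixed data alone, one of the sequences
$$\mu(F'\,\Theta_0\,\Xi_{n-r/2})$$
is non-zero at $y$. The same then holds with $F'$ replaced by one of finitely many series $\Theta_1$ of the form \eqref{E:thetaser}, for a matrix $S_1$ of size $e_1$ and a polynomial $Q_1$.

Apply Lemma \ref{L:FJ} to $S=S_0\oplus S_1$, and take $\beta_1={\rm diag}(S,\beta_1')$. Then $B$ has three blocks $S_0x^{(0)}$, $S_1x^{(1)}$ and $B'$. Up to a constant, the product $\Theta_1\Theta_0\Xi_{n-r/2}$ is the $\beta_1$-th coefficient of the restriction of $\mathcal E_n^\circ$ multiplied by
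$$\Psi(\beta')\,Q_0(x^{(0)})\,Q_1(x^{(1)})\,\rho_0(B'^*)w.$$
This function of $(B,\beta_2)$ is continuous, transforms by $\rho_0$, and vanishes at singular $\beta$. It is supported on matrices $B$ with a left inverse. Since $\mu=\alpha^{-a}\mu U^a$ for all $a$, the value of $\mu$ does not change if we set $\beta_2=0$ in this function. It then becomes a bounded $\Lambda_M$-valued function $\Phi_M$ of the kind allowed in \S\,\ref{SS:tower}.

Thus a coefficient of $\E_r$ is non-zero at $y$, and stage $r$ does not vanish. The integer $r$ depends only on $\delta$, $\M'$ and the data defining $\vartheta$.\qed

\end{document}
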